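\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sO}{\mathcal O}
\newcommand{\sV}{\mathcal V}
\newcommand{\LL}{\mathbb L}
\newcommand{\bV}{\mathbf V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\title[Stratified bundles on formal germs]{Stratified bundles are trivial on every simply connected subscheme of a formal germ in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
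We prove Gieseker's conjecture for every locally closed subscheme of $\Spec k[[x_1,\dots,x_N]]$, with no assumption on its singularities or on its boundary. We also prove it, together with its relative form, for complements of subsets of codimension $\ge2$ in projective schemes over complete local rings. This contains the theorem of Esnault and Mehta.
\end{abstract}
\maketitle

\section{Introduction}

Let $U$ be the complement of an analytic subset in a compact complex space, or in a small neighbourhood of a point of a complex space. If $U$ is connected, its fundamental group is finitely generated. By Malcev \cite{Mal} and Grothendieck \cite{Gr}, such a group has no nontrivial linear representation unless it has a nontrivial finite quotient. So if $U$ has no nontrivial finite covering, all local systems on $U$ are trivial. This argument is indifferent to singularities, and it treats the global and the local situation alike.

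Now fix an algebraically closed field $k$ of characteristic $p>0$. The role of local systems is played by \emph{stratified bundles}. These are sequences $E=(E_n)_{n\ge0}$ of vector bundles with isomorphisms $F^*E_{n+1}\simeq E_n$, where $F$ is the absolute Frobenius. Gieseker \cite{G} conjectured that they are trivial on a smooth projective variety whose \'etale fundamental group $\pi_1$ is trivial. Esnault and Mehta \cite{EM} proved this.

By a \emph{germ} we mean the spectrum of a complete noetherian local $k$-algebra with residue field $k$. An open subscheme is \emph{big} if its complement has codimension $\ge2$ in every irreducible component. We prove the following.

\begin{thm}\label{main}
Let $U$ be a connected scheme of one of the following two kinds:
\begin{itemize}
\item[i)] an arbitrary open subscheme of a germ;
\item[ii)] a big open subscheme of a scheme which is projective over a germ.
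\end{itemize}
If $\pi_1(U)=\{1\}$, then every stratified bundle on $U$ is trivial.
\end{thm}

The scheme $U$ may be singular, non-normal or reducible. Case i) covers all locally closed subschemes of $\Spec k[[x_1,\dots,x_N]]$, for instance the regular locus of a normal singularity whose singular locus has any dimension. Since $\Spec k$ is a germ, case ii) contains \cite{EM}. We deduce the theorem from a relative statement.

\begin{thm}\label{rel}
Let $X$ and $X_V$ be projective over (possibly different) germs. Let $U\subset X$ and $V\subset X_V$ be connected big open subschemes, and let $f:X_V\to X$ be a $k$-morphism with $f(V)\subset U$. If $\pi_1(V)\to\pi_1(U)$ is trivial, then every stratified bundle on $U$ becomes trivial on $V$.
\end{thm}

It follows that if $\pi_1(U)$ is finite, all stratified bundles come from its representations (Corollary \ref{finite}). It also follows that stratified bundles extend across the singularities of a normal projective variety whenever finite \'etale coverings do (Corollary \ref{extend}).

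The closest earlier results concern varieties over a field. Esnault and Srinivas treated the regular locus of a normal projective variety over $\bar{\mathbb F}_p$ \cite{ES1}, and proved Theorem \ref{rel} for smooth projective varieties \cite{ES2}. Langer and Zhang \cite{LZ} proved Gieseker's conjecture for normal proper varieties. Our theorems contain these results, except for the non-projective case of \cite{LZ}. Morphisms of projective varieties which are surjective or bijective on $\pi_1$ are studied in \cite{SZ} and \cite{La}.

Let us explain the idea of the proof. Esnault and Mehta place the $E_n$ in a moduli space of stable bundles, on which Frobenius pullback defines a rational map, the Verschiebung. Hrushovski's theorem gives periodic points, and periodic bundles define \'etale coverings. On an open subscheme of a germ we have neither slopes nor moduli spaces at our disposal. We therefore carry out their strategy only on a surface in $U$. The main problem is then to extend the resulting covering from the surface to $U$.

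The steps are as follows. In section 2 we reduce to germs, and give a criterion for a formal stratified bundle along a surface to be algebraic. In section 3 we show that on a punctured surface the $E_n$ lie in a family of finite type with a Verschiebung, and we find periodic points over $k$. In section 4 we show that the generic member of this family is algebraic. The Artin--Rees lemma then places the infinitely many obstructions to algebraization in one module, to which generic freeness applies. So algebraicity passes from the generic member to the periodic ones. A similar specialization gives the gluing along the non-normal locus. Section 5 contains remarks and questions.

\section{Reduction to punctured surfaces}

A \emph{punctured surface} is the complement of the closed point in a reduced germ of pure dimension $2$. We use the following facts without further comment.

Finite \'etale coverings and stratified bundles descend along $h$-coverings of noetherian schemes, in particular along finite surjections. See \cite[IX]{SGA1} and \cite{Ry} for the former, and Bhatt's theorem \cite[Theorem 2.2]{LZ} for the latter. Both are insensitive to nilpotents. Explicitly, a morphism $T_{\rm red}\to Y$ with $T$ noetherian gives $\rho_b:T\xrightarrow{F^b}T_{\rm red}\to Y$ for $b\gg0$. A stratified bundle $E$ on $Y$ then gives the bundles $\rho_b^*E_{n+b}$ on $T$.

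On a connected noetherian scheme, a morphism of stratified bundles which vanishes at one point is zero, by Krull's intersection theorem. On the schemes of Theorem \ref{main}, endomorphisms of a trivial stratified bundle are therefore matrices over $k$. In particular its direct summands are trivial.

On a germ every stratified bundle is trivial. Indeed, choose bases $e_n$ of $E_n$ with $F^*e_{n+1}=e_n$ at the closed point, and take $\lim_jF^{j*}e_{n+j}$. Taking global sections, we see that a stratified bundle on a punctured surface is trivial as soon as infinitely many, hence all, of the $E_n$ are trivial.

\begin{lem}\label{big}
Let $U$ be a connected dense open subscheme of a reduced germ $X$. If $\pi_1(U)$ is finite, then $U$ is big.
\end{lem}
\begin{proof}
Otherwise the normalization $X_1$ of some component contains a prime divisor $D$ lying over $X\setminus U$. Let $h$ be a rational function on $X_1$ whose only pole is a simple pole along $D$. Let $c\ne0$ be an element of the conductor which is zero on the other components. Then $ch^n$ is regular on $U$. For infinitely many $n$ its pole order along $D$ is positive and prime to $p$. The equations $w^p-w=ch^n$ thus define infinitely many distinct $\mathbb Z/p$-coverings of $U$.
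\end{proof}

\begin{lem}\label{cone}
It suffices to prove Theorem \ref{rel} when $X$ and $X_V$ are germs.
\end{lem}
\begin{proof}
We may assume that $X$ and $X_V$ are reduced. Let $L$ be ample on $X$, let $\sV=L^{\oplus b}$ with $b\ge2$, and put
\[
\bV=\Spec_X\Sym\sV,\qquad R^{\rm gr}=\bigoplus_nH^0(X,\Sym^n\sV),\qquad R=\prod_nH^0(X,\Sym^n\sV).
\]
The morphism $\bV\to\Spec R^{\rm gr}$ is proper. It is an isomorphism away from the image of the zero section, which has codimension $\ge b$ in each component. The ring $R$ is the completion of $R^{\rm gr}$ at its homogeneous maximal ideal. By excellence, $\hat\bV=\bV\otimes_{R^{\rm gr}}R\to X$ is a regular morphism. Fix a subbundle of $\bV$ of corank $2$, and let $U^c$ be the part of $\hat\bV$ lying over $U$ and outside this subbundle. It is a big open subscheme of the germ $\Spec R$.

If $X_1$ is normal, integral and finite over $X$, then $\hat\bV\times_XX_1$ is normal, and proper over $R$ with connected closed fibre. So it is irreducible. Hence $U^c\to U$ is faithfully flat with geometrically irreducible fibres. Pullback of finite \'etale coverings along it, or along any base change, is therefore fully faithful.

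We claim that every covering of $U^c$ comes from $U$. By descent and full faithfulness we may assume $X$ normal. Suppose first that $U$ is regular. By purity $\pi_1(U^c)=\pi_1(\hat\bV|_U)$, so it suffices to show that the zero section is surjective on $\pi_1$. Suppose a connected covering has a section over the zero section. Then it has one over the formal completion along it, whose ring of functions is $R$ because $U$ is big. So the normalization of $R$ in the covering has an $R$-algebra map to $R$, and the covering has degree $1$. For normal $U$, a covering of $U^c$ thus comes over $U_{\rm reg}$ from a covering of $U_{\rm reg}$. Normalization commutes with the regular surjection $U^c\to U$, so the normalization of $U$ in this covering is \'etale. Hence $\pi_1(U^c)=\pi_1(U)$.

Next, a trivialization on $U^c$ of a stratified bundle on $U$ descends to $U$. For $X$ normal, extend it to $\hat\bV|_U$ and restrict it to the zero section. In general, the trivialization so obtained on the normalization respects the descent datum, since it does so after a faithfully flat pullback.

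Finally, take $b=2$ for $X$. For $X_V$ choose the data so that there is a surjection of vector bundles $\bV_V\to f^*\bV$, and take its kernel as the subbundle. We get a morphism of germs sending $V^c$ to $U^c$, and $\pi_1(V^c)\to\pi_1(U^c)$ is trivial. The lemma follows.
\end{proof}

Let now $X=\Spec R$ be a normal germ of dimension $e+2$, and let $U$ be a big open subscheme not containing the closed point. A \emph{test surface} is a punctured surface $Y\subset U$ with closure $V(z_1,\dots,z_e)_{\rm red}$, where $x,y,z_1,\dots,z_e$ is a system of parameters. By prime avoidance, any finite set of closed points of $U$ lies on a test surface. Every divisor of $X$ meets $Y$, so every open neighbourhood of $Y$ is big.

Put $A_0=k[[x,y]]$, $A=A_0[[z_1,\dots,z_e]]$ and $\fp=(z_1,\dots,z_e)\subset A$. Let $P$ be the punctured spectrum of $A_0$. Generators of $\Hom_A(R,A)$ give an embedding $\iota:R\to A^{N_0}$. Its cokernel is torsion-free, since $R$ is reflexive over $A$. The ideals
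\[
I_l=\iota^{-1}(\fp^lA^{N_0})=\{h\in R:\lambda(h)\in\fp^l\text{ for all }\lambda\in\Hom_A(R,A)\}
\]
satisfy $\fp I_l\subset I_{l+1}$. By the Artin--Rees lemma, $I_{l+c_0}\subset\fp^lR$ for some $c_0$. Let $Y_l$ be the punctured spectrum of $R/I_l$. The sheaves defined by the $I_l/I_{l'}$ are torsion-free on $P$, hence locally free. The $Y_l$ define the formal completion $\hat U$ of $U$ along $Y$. A stratified bundle $G$ on $Y$ extends uniquely to a stratified bundle $(\hat G_n)$ on $\hat U$.

\begin{lem}\label{AR}
Let $E$ be a vector bundle on an open neighbourhood of $Y$, and let $M$ be its module of sections. Then $M=H^0(\hat U,E)$. Moreover there is a $c$ such that, for all $l$, every section of $E$ on $Y_{l+c}$ agrees on $Y_l$ with an element of $M$.
\end{lem}
\begin{proof}
The module $M$ is finite and reflexive. Generators of its dual give $M\to R^{N_1}$, which is locally split along $Y$ and has torsion-free cokernel. Composing with $\iota$, we can write $M=\ker(\theta:A^N\to A^{N'})$ in such a way that $E|_{Y_l}$ embeds into $(A/\fp^l)^N$ over $P$. Now $H^0(P,A/\fp^l)=A/\fp^l$. So a section on $Y_l$ is represented by some $v\in A^N$ with $\theta v\equiv0$ modulo $\fp^l$. Passing to the limit gives the first assertion. The Artin--Rees lemma for the image of $\theta$ gives the second.
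\end{proof}

\begin{prop}\label{lef}
Let $U$ be a big open subscheme of any reduced germ, not containing the closed point. There is a closed punctured surface $S\subset U$ such that every stratified bundle on $U$ which is trivial on $S$ is trivial.
\end{prop}
\begin{proof}
Let $U'\to U$ be the normalization. Choose a finite set $\Sigma$ of closed points of $U$ such that every connected component of $U'\times_UU'$ has a point over $\Sigma$. In each component of $U'$ choose a test surface containing the points over $\Sigma$, and let $S$ be the union of their images. A trivialization on $S$ extends to the formal completions along the test surfaces, and then to $U'$ by Lemma \ref{AR}. Its two pullbacks to $U'\times_UU'$ agree over $\Sigma$, hence everywhere. So it descends.
\end{proof}

We return to the normal case. A map $\varphi\in\Hom_R(F^n_*R,R)$ sends $\fp^{p^n(l+e)}R$ into $\fp^lR$, so it acts on $\sO_{\hat U}$. For a bundle $G$ it induces $F^{n*}G\to G$, $s\otimes h\mapsto\varphi(h)s$.

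Let $\xi$ be a regular point of $X$, so that $F_*R$ is free at $\xi$. Choose $\varphi\in\Hom_R(F_*R,R)$ such that $\gamma=\varphi(1)$ does not vanish at $\xi$. Put $\delta=\gamma^2$ and $\psi(h)=\varphi(\gamma^{p-2}h)$. Then $\psi(\delta)=\delta$, so the maps $\varphi_n(h)=\psi^n(\delta h)$ satisfy $\varphi_n(1)=\delta$ for all $n$. This device comes from the theory of test elements \cite{HH}. It makes Lemma \ref{AR} uniform in $n$.

\begin{lem}\label{unif}
Let $E$ be a stratified bundle on $U$. There is a $c$ such that, for all $n$ and $l$ and all $s\in H^0(Y_{l+c},E_n)$, the section $\delta s$ agrees on $Y_l$ with an element of $H^0(U,E_n)$.
\end{lem}
\begin{proof}
Let $c_1$ be the constant of Lemma \ref{AR} for $E_0$. Put $c=2c_0+c_1+e$ and $q=p^n$. Then $F^{n*}s$ is a section of $E_0$ defined modulo $\fp^{q(l+c-c_0)}$. It agrees modulo $\fp^{q(l+e)}$ with some $s'\in H^0(U,E_0)$. So $\varphi_n(s')\equiv\delta s$ modulo $\fp^l$.
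\end{proof}

\begin{lem}\label{alg}
Let $G$ be a stratified bundle of rank $r$ on $Y$ with trivial determinant. Assume that for infinitely many $n$, the bundle $\hat G_n$ has $r$ sections with nonzero determinant. Then every $M_n=H^0(\hat U,\hat G_n)$ is a finite $R$-module, locally free along $Y$, with completion $\hat G_n$.
\end{lem}
\begin{proof}
By pullback the assumption holds for all $n$. Determinants of sections lie in $H^0(\hat U,\sO)=R$ and generate an ideal $\fd_n\neq0$. By Cramer's rule $M_n$ embeds in $R^r$. The evaluation map $M_n\otimes\sO_{\hat U}\to\hat G_n$ extends to the double dual, so $M_n$ is reflexive of rank $r$.

Let $\xi$ be a point of codimension $1$. As $F_*R$ is free at $\xi$, there is an identity $h^pu=\sum_ib_i\psi_i(u)^p$ for all $u\in R$, with $h(\xi)\ne0$, $b_i\in R$ and $\psi_i\in\Hom_R(F_*R,R)$. For $s\in M_n$ it gives $h^ps=\sum_ib_iF^*(\psi_is)$, with $\psi_is\in M_{n+1}$. Thus
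\[
h^{pr}\fd_n\subset\fd_{n+1}^{[p]}\subset\fd_n .
\]
So the order of $\fd_n$ at $\xi$ is infinitely divisible by $p$, hence zero. Over the normal ring $\hat\sO_{U,u}$, for $u\in Y$, evaluation is therefore a map of reflexive modules which is bijective in codimension $1$. So it is bijective.
\end{proof}

The last lemma is a variant of the stratifications of branch loci in \cite{GKP} and \cite{St}.

\begin{lem}\label{points}
An excellent normal noetherian scheme $U$ has a finite set of closed points with the following property: finite \'etale coverings of any big open subscheme $U_1$ containing this set extend to $U$.
\end{lem}
\begin{proof}
An open set is stable under generization, so we may use non-closed points too. By purity we may assume $U_1\supset U_{\rm reg}$. By Gabber's local uniformization theorem \cite[Introduction, Th\'eor\`eme 2]{ILO}, there is an $h$-covering $U'\to U$ of finite type with $U'$ regular and all components dominant. Let $T$ be the normalization of $(U'')_{\rm red}$, where $U''=U'\times_UU'$. Take the images in $U$ of the generic points of
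\[
U'\times_U(U\setminus U_{\rm reg}),\qquad T,\qquad T\times_{U''}T,\qquad U'\times_UU'\times_UU'.
\]
The preimage of $U_1$ in $U'$ is then big, so the pulled back covering extends to $U'$ by purity. Its descent isomorphism extends to $T$ by normality. By density it descends to $U''$ and satisfies the cocycle condition. We conclude by $h$-descent.
\end{proof}

\section{Periodic bundles on punctured surfaces}

Let $Y$ be any punctured surface. Then $B=H^0(Y,\sO)$ is a finite product of complete Cohen--Macaulay local rings, and is free over a subring $A_0=k[[x,y]]$. Put $\fn=(x,y)B$. For a bundle $E$ of rank $r$ with trivial determinant, let $\fa(E)\subset B$ be the ideal generated by determinants of $r$ global sections. It contains a power of $\fn$, and it equals $B$ if and only if $E$ is trivial.

\begin{prop}\label{bound}
If $E$ is a stratified bundle on $Y$ with trivial determinant, there is an $N$ with $\fn^N\subset\fa(E_n)$ for all $n$.
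\end{prop}
\begin{proof}
Let $B'$ be the normalization of $B$, let $Y'$ be that of $Y$, and put $Q_n=H^0(Y',E_n)$. We first use the Noether different, as in \cite[Chapter 6]{Yo}. Given a closed point $u'\in Y'$, choose parameters $x',y'$ whose differentials form a basis at $u'$. Then $B'$ is unramified at $u'$ over $A'=k[[x',y']]$. So there is $\sum a_j\otimes b_j\in B'\otimes_{A'}B'$, killed by the ideal of the diagonal, such that $h=\sum a_jb_j$ is nonzero at $u'$. The reflexive module $Q_n$ is $A'$-free. The map $s\mapsto\sum a_j\otimes b_js$ thus factors multiplication by $h$ through a free $B'$-module. Hence $h^r\in\fa(E_n|_{Y'})$. Varying $u'$, we find $N_1$ with
\begin{equation}\label{norm}
\fn^{N_1}\subset\fa(E_n|_{Y'})\quad\text{for all }n.
\end{equation}

Multiplying by the $r$-th power of the conductor, we get a nonzerodivisor $f\in\fn$ which lies in the conductor and in all $\fa(E_n)$. It has finitely many zeros $u$ on $Y$. Each $\kappa(u)$ is a Laurent series field, with valuation $v_u$, and
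\[
{\rm length}\,B/(f,g)=\sum_u{\rm length}(\sO_{Y,u}/f)\,v_u(g).
\]
Taking general linear combinations, it suffices to find for each $u$ elements $g\in\fa(E_n)$ with $v_u(g)$ bounded independently of $n$.

Fix $u$ and put $L=\kappa(u)$. Let $u_i$ be the points of $Y'$ over $u$, with residue fields $L_i$, and let $v$ extend $v_u$. Fix $t\in\fn$ nonzero at $u$. For a lattice $\Gamma$ in $E_n(u)\otimes L_i$, let $v(\Gamma)$ be the valuation of its determinant. Frobenius pullback multiplies it by $p$. Let $\Gamma_{n,i}$ be the $\sO_{L_i}$-lattice spanned by $Q_n$. By \eqref{norm}, $v(\Gamma_{n,i})$ is bounded above. Choose a lattice $\Gamma_0\subset E_0(u)$ with $\Gamma_{0,i}\subset\Gamma_0\otimes\sO_{L_i}$ for all $i$, and put
\[
\Gamma_n=\{w\in E_n(u):F^{n*}w\in\Gamma_0\}.
\]
The lattice $\Gamma_n\otimes\sO_{L_i}+\Gamma_{n,i}$ is sent into $\Gamma_0\otimes\sO_{L_i}$ by $F^{n*}$. So its valuation is at least $p^{-n}v(\Gamma_0)$. Hence $t^c\Gamma_n\subset\Gamma_{n,i}$, with $c$ independent of $n$.

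Next we bound $v(\Gamma_n)$ above. Let $L_s$ be the separable closure of $L$ in $L_1$, and choose $b$ with $L_1^{p^b}\subset L_s$. Let $(\beta_j)$ be a basis of $\sO_{L_s}$ over $\sO_L$, with trace dual basis $(\beta_j^*)$. For $w\in\Gamma_{n+b,1}$, the vector $w'=F^{b*}w$ is defined over $L_s$, and $w'=\sum\beta_j^*{\rm Tr}(\beta_jw')$. The trace commutes with Frobenius, so ${\rm Tr}(\beta_jw')\in\Gamma_n$. Thus $v(\Gamma_n)\le p^bv(\Gamma_{n+b,1})+{\rm const}$.

The image of $B'$ has finite colength in the product of the valuation rings of the residue fields at the zeros of $f$ on $Y'$. So, after enlarging $c$, for each $w\in\Gamma_n$ there is $s\in Q_n$ with value $t^cw$ at every $u_i$ and value $0$ at the other zeros of $f$. Locally on $Y$, such an $s$ is a section of $E_n$ plus a section of $\sqrt{f\sO_{Y'}}\,E_n$. As $f$ lies in the conductor, $F^{b'*}s\in H^0(Y,E_{n-b'})$ for a fixed $b'$ and all $n\ge b'$. Letting $w$ run through a basis of $\Gamma_n$ and taking the determinant gives the required element of $\fa(E_{n-b'})$.
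\end{proof}

We now define families. Let $D$ be a finite product of rings of germs, with radical $\mathfrak r$, and let $\Lambda$ be a $k$-algebra. Let $D_\Lambda$ be the localization of $D\otimes_k\Lambda$ at $1+\mathfrak r\otimes\Lambda$. For a subscheme $T\subset\Spec D$, let $T_\Lambda$ be its preimage in $\Spec D_\Lambda$. This is flat over $T$, and is compatible with finite maps $D\to D'$ and with filtered colimits in $\Lambda$.

If $Z=\Spec\Lambda$ is an integral affine variety, we also write $T_Z$. A bundle $\sE$ on $T_Z$ has fibres $\sE_t$ on $T$ for $t\in Z(k)$. Bundles and morphisms on $T_{k(Z)}$ spread out after shrinking $Z$.

The ring $(A_0)_{k(Z)}$ is regular local of dimension $2$. So \emph{a vector bundle on $P_Z$ becomes trivial after shrinking $Z$}. Its $H^0$ and $H^1$ then commute with base change, and its $H^1$ is a free $\Lambda$-module. In particular, for $\sE$ on $Y_Z$ with trivial determinant, $\fa(\sE)$ commutes with base change after shrinking. By Nakayama's lemma, whether an ideal contains $\fn^N$ can be tested modulo $\fn^{N+1}$. So on a dense open subset of $Z$, such a containment holds in a fibre if and only if it holds over $k(Z)$.

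For $\alpha=(\alpha_0,\dots,\alpha_r)$ without common zero on $Y_\Lambda$, let $E(\alpha)$ be the cokernel of $\alpha:\sO\to\sO^{r+1}$. Given $N$, put $N'=N^2\,{\rm rank}_{A_0}B$. Choose a $k$-linear complement $H$ to $\fn^{N'+1}$ in $B$.

\begin{lem}\label{param}
Let $K$ be a finitely generated field over $k$. Let $E$ be a bundle of rank $r$ on $Y_K$ with trivial determinant and $\fn^N\subset\fa(E)$. Then $E\simeq E(\alpha)$ for some $\alpha\in(H\otimes K)^{r+1}$ with $\fn^{N'}\subset(\alpha)$.
\end{lem}
\begin{proof}
Generators of $H^0(E)$ define a map from $Y_K$ to a Grassmannian, which extends to the blow-up of $\fa(E)$. So $E$ extends to a bundle on the blow-up generated by the same sections. The closed fibres have dimension $\le1$, so $r+1$ general linear combinations still generate it. If $\alpha$ consists of their signed minors, then $E\simeq E(\alpha)$, and $\alpha$ generates the pullback of $\fa(E)$. So do two general combinations $f,g$ of the $\alpha_i$. Thus $(f,g)$ is a reduction of $\fa(E)$. Since $B_K$ is Cohen--Macaulay, the colength of $(f,g)$ is the multiplicity of $\fa(E)$, which is at most $N'$. Hence $\fn^{N'}\subset(\alpha)$. Changing $\alpha$ modulo $\fn^{N'+1}\subset\fn\cdot(\alpha)$ amounts to applying an invertible matrix, so we may take its entries in $H\otimes K$.
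\end{proof}

\begin{prop}\label{family}
Let $E$ be as in Proposition \ref{bound}. There are an integral affine variety $Z$, a bundle $\sE$ on $Y_Z$ with trivial determinant, an integer $a\ge1$, a dense open $Z^\circ\subset Z$ and a dominant $k$-morphism $\sigma:Z^\circ\to Z$ such that:
\begin{itemize}
\item[i)] $\sigma^*k(Z)\subset k(Z)^p$, and $\sigma^*\sE\simeq F^{a*}\sE$ on $Y_{Z^\circ}$;
\item[ii)] for every $n_0$, the points $t\in Z(k)$ with $\sE_t\simeq E_n$ for some $n\ge n_0$ are dense.
\end{itemize}
\end{prop}
\begin{proof}
Take $N$ from Proposition \ref{bound}. We define a Verschiebung $\Psi$ on part of the affine space $H^{r+1}$, by noetherian induction. Consider an integral closed subvariety, with function field $K$ and tautological tuple $\alpha$, and the two conditions
\[
\fn^{N'}\subset(\alpha),\qquad\fn^N\subset\fa(F^*E(\alpha)).
\]
If one of them fails over $K$, we discard a dense open subset on which it fails. Otherwise, note that $F^*E(\alpha)=E(\alpha_0^p,\dots,\alpha_r^p)$ is defined over $K^p$. Lemma \ref{param} over $K^p$ gives $\beta\in(H\otimes K^p)^{r+1}$ with $E(\beta)\simeq F^*E(\alpha)$ and $\fn^{N'}\subset(\beta)$. We spread all this out to a dense open subset and put $\Psi=\beta$ there. In the end $\Psi$ is a morphism on each of finitely many strata, and these contain all $k$-points satisfying the two conditions.

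Let $\Theta_n$ be the set of $k$-points $\alpha$ with $\fn^{N'}\subset(\alpha)$ and $E(\alpha)\simeq E_j$ for some $j\ge n$. It is nonempty, and $\Psi(\Theta_{n+1})\subset\Theta_n$. For $n\ge1$, the sets $\Theta_n'=\Psi^n(\Theta_{2n})\subset\Theta_n$ satisfy
\[
\Theta'_{n+1}\subset\Theta'_n\cap\Psi(\Theta'_n).
\]
Their closures stabilize to a nonempty closed set $\Omega$, contained in the closure of $\Psi(\Omega)$. So each generic point of $\Omega$ of maximal dimension is the image under $\Psi$ of another such point. Hence $\Psi$ permutes these points, and some $\Psi^a$ fixes one of them. Take for $Z$ a small open subset of its closure, with $\sigma=\Psi^a$ and $\sE=E(\alpha)$.
\end{proof}

We use Hrushovski's theorem (\cite[Corollary 1.2]{H}, see also \cite{Va}) in the following form. Let $\sigma$ be a dominant rational self-map of a geometrically irreducible variety over a finite field, with Frobenius endomorphism $\Phi$. Then the points $u$ with $\sigma(u)=\Phi^m(u)$ for some $m\ge1$ are dense. We lift such points to $k$, in the spirit of \cite{Fa}.

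\begin{lem}\label{periodic}
However $Z^\circ$ is shrunk, $\sigma$ has a periodic $k$-point whose orbit lies in $Z^\circ$.
\end{lem}
\begin{proof}
We may assume $Z$ smooth. Spread out $Z$, $Z^\circ$ and $\sigma$ over a finitely generated subring of $k$. We can arrange that $Z$ is smooth with geometrically irreducible fibres, that $\sigma$ is dominant on the fibres, and that its relative differential vanishes. In a closed fibre choose $u\in Z^\circ$ with $\sigma(u)=\Phi^m(u)$. Its orbit consists of Galois conjugates of $u$. So it lies in $Z^\circ$ and is periodic, say of period $d$. The scheme
\[
\{(t_i)\in(Z^\circ)^{\mathbb Z/d}:\sigma(t_{i+1})=t_i\}
\]
is thus nonempty. It is \'etale over the base by the Jacobian criterion. So its generic fibre is nonempty, and it has a $k$-point.
\end{proof}

\section{Proof of the main theorems and their corollaries}

\begin{thm}\label{key}
Let $U$ be a big open subscheme of a reduced germ $X$, not containing the closed point. Let $S$ be a punctured surface, and let $g:S\to U$ be induced by a finite morphism of germs $\bar S\to X$. If $E$ is a stratified bundle on $U$ with $g^*E$ nontrivial, then some finite \'etale covering of $U$ is nontrivial on $S$.
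\end{thm}

We first make the necessary choices. Replacing $E$ by $E\oplus(\det E)^{-1}$, we assume that $\det E$ is trivial. Let $r$ be the rank. A \emph{chart} is a normal germ, finite over $X$, in which the preimage of $U$ is big. Let $X'$ be the disjoint union of the normalizations of $X$ and of $\bar S$. It is a union of charts. Let $U'\subset X'$ be the preimage of $U$, and put $U''=U'\times_UU'$.

Consider an irreducible component of $X'\times_XX'$ which meets $U''$. We choose a finite surjection onto it from a normal germ $W$, such that the two projections factor as
\begin{equation}\label{factor}
W\to X_\nu\to X'\qquad(\nu=1,2),
\end{equation}
where $X_\nu$ is a chart and each arrow sends the generic point to a regular point.

This is possible. If the image of the projection has codimension $\le1$ in a component of $X'$, take that component for $X_\nu$. Otherwise let $w$ be the dimension of the image. Cut $X'$ successively by elements of the ideal of the image, chosen by prime avoidance. We obtain an irreducible closed subset of dimension $w+1$ which contains the image, meets $X'\setminus U'$ in dimension $\le w-1$, and meets $X'_{\rm reg}$. Let $X_\nu$ be its normalization. A divisor of $X_\nu$ lies over the image, so \eqref{factor} exists once the function field of $W$ is large enough.

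Let $W_U$ be the preimage of $U$ in $W$. The disjoint union $\tilde U$ of the $W_U$ is finite and surjective over $U''$. Choose a finite set $\Sigma$ of closed points of $U$ such that:
\begin{itemize}
\item[a)] in each of our charts, the preimage of $\Sigma$ is nonempty and contains the set of Lemma \ref{points} for the preimage of $U$;
\item[b)] each connected component of $\tilde U$, of $\tilde U\times_{U''}\tilde U$ and of $U'\times_UU'\times_UU'$ has a point over $\Sigma$;
\item[c)] the non-normal points of $S$ lie over $\Sigma$.
\end{itemize}
In each chart choose a test surface containing the points over $\Sigma$. The union $Y\subset U$ of their images is a punctured surface containing $\Sigma$ and $g(S)$. Apply Proposition \ref{family} to $E|_Y$. Since $g^*E_n$ is nontrivial for $n\gg0$, we can shrink $Z^\circ$ so that $g^*\sE_t$ is nontrivial for all $t\in Z^\circ(k)$.

Let $T$ be a finite $U$-scheme with image in $Y$. For $m\gg0$ put $\sG_m=\rho_{am}^*\sE$, a bundle on $T_Z$. By Proposition \ref{family}:
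\begin{itemize}
\item[(1)] $\sG_{m+1}=\sigma^*\sG_m$ over $Z^\circ$;
\item[(2)] for $t$ in a dense subset of $Z(k)$, the fibre of $\sG_m$ at $t$ is the pullback to $T$ of some $E_n$, functorially in $T$.
\end{itemize}

Let $K$ be an algebraic closure of $\varinjlim(k(Z),\sigma^*)$. It comes with generic points $\tau_m:\Spec K\to Z$ such that $\sigma\tau_{m+1}=\tau_m$. The $\tau_m^*\sE$ are the terms of index $am$ of a stratified bundle on $Y_K$.

For a periodic orbit $(t_m)$ in $Z^\circ(k)$, with $\sigma(t_{m+1})=t_m$, put
\[
O=\varinjlim\sO_{Z,t_m}\subset K.
\]
This is a local ring with residue field $k$, and the $\tau_m$ are defined over it. By (1), the bundle $\sG=\tau_m^*\sG_m$ on $T_O$ does not depend on $m$. A \emph{formal section} of $\sG$ on a chart is a compatible system of sections on the schemes $(Y_l)_O$ attached to its test surface. The next proposition is the central step.

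\begin{prop}\label{integral}
After shrinking $Z^\circ$, the following holds for every periodic orbit in $Z^\circ(k)$. On each of our charts, $\sG$ has $r$ formal sections whose specializations under $O\to k$ form a basis at each point over $\Sigma$. The same is true for the dual $\sG^\vee$.
\end{prop}
\begin{proof}
We work on one chart $\Spec R$ and use the notation of section 2 for it. The proof for the dual is the same.

\emph{Step 1: the generic bundle is algebraic.} We extend scalars to $R\hat\otimes_kK$, which is normal because $k$ is perfect. We check the hypothesis of Lemma \ref{alg} there. The determinant is trivial as a stratified bundle, because its terms are trivial.

Take $\delta$ and $c$ from Lemma \ref{unif}, and choose $l$ with $\delta^r\notin I_l$. Pulling back $r$ generically independent sections of $\sE$, we get sections $s_i$ of some $\sG_m$ on $(Y_{l+c})_{k(Z)}$. Their determinant is invertible at the generic points. As $Y_l$ has no embedded points, the $\delta s_i$ have nonzero determinant on $(Y_l)_{k(Z)}$.

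Let $l'>l+c$. By (1) we can increase $m$ so that $\sG_m$ is defined on $(Y_{l'})_Z$. The obstruction to lifting $\delta s_i|_{Y_l}$ to $Y_{l'}$ lies in
\[
H^1(P_{Z'},\sG_m\otimes I_l/I_{l'}),
\]
for a dense affine open $Z'\subset Z$. If $Z'$ is small, this is a free $\sO(Z')$-module. By (2) and Lemma \ref{unif} the obstruction vanishes at a dense set of points, so it is zero.

Over $K[[x,y]]$, the lifts to the various $Y_{l'}$ form an inverse system of nonempty cosets in finite modules. By linear compactness its limit is nonempty. So the term of index $0$ has $r$ formal sections with nonzero determinant. Shifting the $\tau_m$ gives the same for all indices divisible by $a$, and Lemma \ref{alg} applies.

Thus over $K[[x,y]]$ the formal sections generate $\sG$. By Lemma \ref{AR} there is a $c_1$ such that every section on $Y_{l+c_1}$ agrees on $Y_l$ with a formal section, for all $l$.

\emph{Step 2: shrinking.} Fix $l_0$ such that $Y_{l_0}$ contains the test surface. Fix $m$ such that $\sG_m$ is defined on $Y_{l_0+c_1}$ and modulo $\fp^{c_1+1}$. By Step 1 and faithfully flat base change, $\sG_m$ is generated by its sections on $(Y_{l_0+c_1})_{k(Z)}$. Choose $r$ of them which form a basis over $\Sigma$. They spread out with this property over a dense affine open $Z'\subset Z$.

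Consider the module
\[
\mathcal N=\bigoplus_{l\ge0}I_l/I_{l+c_1+1}.
\]
It is killed by $\fp^{c_1+1}$, so $\sG_m\otimes\mathcal N$ is defined. It is also a module over $A_0[\zeta_1,\dots,\zeta_e]$, where $\zeta_i$ multiplies by $z_i$ and raises $l$ by one. Through $\iota$ it embeds in a finite sum of powers of the ideal $(\zeta)$, hence in a finite free module. The bundle $\sG_m$ is a subbundle of a trivial bundle, since it lives on a quasi-affine scheme. So $Q=H^0(P_{Z'},\sG_m\otimes\mathcal N)$ is finite over $(A_0)_{Z'}[\zeta]$.

Each graded piece of $Q$ is the module of sections of a vector bundle on $P_{Z'}$, so $x,y$ is a regular sequence on $Q$. Therefore
\begin{equation}\label{H1}
H^1(P_{Z'},\sG_m\otimes\mathcal N)=\varinjlim_jQ/(x^j,y^j)Q
\end{equation}
is a direct limit of iterated extensions of $Q/(x,y)Q$. The latter is finite over $\sO(Z')[\zeta]$. By generic freeness we can shrink $Z'$ so that \eqref{H1} is flat over $\sO(Z')$. Replace $Z^\circ$ by $Z^\circ\cap Z'$.

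\emph{Step 3: lifting over $O$.} Let $s$ be a section of $\sG$ on $(Y_{l+c_1})_O$. The obstruction to lifting $s|_{Y_l}$ to $Y_{l+c_1+1}$ lies in
\[
H^1(P_O,\sG\otimes I_l/I_{l+c_1+1})=H^1(P_{Z'},\sG_m\otimes I_l/I_{l+c_1+1})\otimes_{\sO(Z')}O.
\]
The equality holds because $H^1$ is the top \v Cech cohomology group and is $(x,y)$-power torsion. For the same reason, the corresponding group over $K[[x,y]]$ is obtained by tensoring with $K$. By flatness the first group injects into the second, where the obstruction vanishes by Step 1. So $s|_{Y_l}$ lifts to $(Y_{l+1+c_1})_O$. Starting from the $r$ sections of Step 2 and iterating, we obtain formal sections which agree with them on $Y_{l_0}$.
\end{proof}

Fix a periodic orbit in $Z^\circ(k)$ by Lemma \ref{periodic}, and let $d$ be its period. Then $F^{ad*}\sE_{t_0}\simeq\sE_{t_0}$. Bundles with such an isomorphism are equivalent to \'etale local systems of $\mathbb F_{p^{ad}}$-vector spaces (\cite[4.1.1]{Ka}, \cite{LS}). So $\sE_{t_0}=\LL\otimes\sO_Y$ for a local system $\LL$ on $Y$, and $g^*\LL$ is nontrivial.

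Let $X_1$ be one of our charts, and let $U_1$ be the preimage of $U$. By Proposition \ref{integral} and periodicity, Lemma \ref{alg} applies to the stratified bundle defined by $\LL$. We get a bundle near the test surface. Its Frobenius structure algebraizes by Lemma \ref{AR}. So $\LL$ extends from the test surface to an open neighbourhood. By a) and Lemma \ref{points}, it extends further to a local system $\LL_1$ on $U_1$. Over $\Sigma$, the system $\LL_1$ is canonically the pullback of $\LL$. It remains to glue these extensions.

\begin{prop}\label{glue}
Let $X_1,X_2$ be two of our charts. Let $W$ be a normal germ with finite $X$-morphisms to $X_1$ and $X_2$ which send the generic point to regular points. Assume that the set $C$ of points of $W$ over $\Sigma$ is nonempty. Then there is an isomorphism $\LL_1|_{W_U}\simeq\LL_2|_{W_U}$ which is the canonical one on $C$.
\end{prop}
\begin{proof}
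Write $W=\Spec D$. Let $D_j$ be the quotient of $D$ by the intersection of the $j$-th symbolic powers of the primes in $C$. Let $C_j$ be its punctured spectrum. Then $D_j\subset\sO(C_j)$, and $D=\varprojlim D_j$ by Chevalley's lemma.

Pairing $H^0(U_1,E_0)$ with $H^0(U_2,E_0^\vee)$ on $W_U$ gives functions which span a finite $D$-module. So they lie in $h^{-1}D$ for some nonzero $h\in D$. If $b$ is such a pairing for $E_n$, then $b^{p^n}$ is one for $E_0$. Hence $(hb)^{p^n}\in D$, and $hb\in D$ by normality.

Choose the elements $\delta_\nu$ of Lemma \ref{unif} on $X_\nu$ to be nonzero on $W$, and put $h'=h\delta_1\delta_2\in D$. By that lemma, for each $j$ there is an $l$, independent of $n$, with the following property. If $s$ and $s'$ are sections of $E_n$ and $E_n^\vee$ on the schemes $Y_l$ of the first and the second chart, then
\begin{equation}\label{pair}
h'\langle s,s'\rangle|_{C_j}\in D_j .
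\end{equation}

Now let $s_i$ and $s'_{i'}$ be the formal sections of $\sG$ on $X_1$ and of $\sG^\vee$ on $X_2$ given by Proposition \ref{integral}. Their restrictions to the $Y_l$ come from sections of $\sG_m$ and $\sG_m^\vee$ over an affine neighbourhood $Z'$ of some $t_m$. Consider the class of $h'\langle s_i,s'_{i'}\rangle$ in the free module $(\sO(C_j)/D_j)\otimes_k\sO(Z')$. By (2) and \eqref{pair} it vanishes at a dense set of points, so it is zero. We specialize under $O\to k$ and let $j$ grow. The specialized pairings then lie in $h'^{-1}D$.

By Lemma \ref{AR}, the specialized $s_i$ and $s'_{i'}$ are algebraic sections of $\LL_1\otimes\sO$ and $\LL_2^\vee\otimes\sO$. They form bases at $C$, hence at the generic point of $W$. In these bases the pairings are the matrix entries of the canonical isomorphism $\LL_1\otimes\sO\simeq\LL_2\otimes\sO$ on the formal completion of $W$ along $C$. So this isomorphism is defined over the function field of $W$. It respects the Frobenius structures, so it comes from an isomorphism of local systems at the generic point. That isomorphism extends to the normal scheme $W_U$.
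\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
The extensions to the components of $U'$ form a local system $\LL'$. Apply Proposition \ref{glue} to $W$ with its maps to $X_1$ and $X_2$ in \eqref{factor}. Apply it also to each $X_\nu$ with its maps to $X_\nu$ and $X'$. Composing, we get an isomorphism between the two pullbacks of $\LL'$ to $\tilde U$ which is canonical over $\Sigma$.

Two morphisms of local systems which agree at a point agree on its connected component. So by b) this isomorphism descends to $U''$ and satisfies the cocycle condition. Hence $\LL'$ descends to a local system $\LL_U$ on $U$. On the normalization of $S$, the pullbacks of $\LL_U$ and $\LL$ are isomorphic, compatibly with their identification on $\Sigma$. By c) this isomorphism descends to $S$. So $g^*\LL_U\simeq g^*\LL$ is nontrivial.
\end{proof}

\begin{proof}[Proof of Theorems \ref{rel} and \ref{main}]
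For Theorem \ref{rel}, Lemma \ref{cone} allows us to assume that $X$ and $X_V$ are reduced germs. If $U$ or $V$ contains the closed point, it is a germ, and there is nothing to prove. Otherwise let $S\subset V$ be given by Proposition \ref{lef}. Only the closed point of its closure $\bar S$ maps to the closed point of $X$, so $\bar S\to X$ is finite. By assumption all finite \'etale coverings of $U$ are trivial on $S$. By Theorem \ref{key} all stratified bundles on $U$ are trivial on $S$, hence on $V$.

Theorem \ref{main} ii) is the case $V=U$. In case i), replace the germ by the reduced closure of $U$. Then $U$ is big by Lemma \ref{big}, and ii) applies.
\end{proof}

\begin{cor}\label{finite}
Let $U$ be as in i) or ii) of Theorem \ref{main}, with $\pi_1(U)$ finite. Then stratified bundles on $U$ are equivalent to finite dimensional $k$-linear representations of $\pi_1(U)$.
\end{cor}
\begin{proof}
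By Lemma \ref{big} we may assume that we are in case ii). By Zariski's main theorem, the universal covering is again of this kind. So its stratified bundles are trivial, and are equivalent to $k$-vector spaces. Galois descent finishes the proof.
\end{proof}

The next corollary is an analogue of the extension theorem for flat bundles of Greb, Kebekus and Peternell \cite{GKP}.

\begin{cor}\label{extend}
Let $X$ be normal, connected and projective over a germ, and let $U\subset X$ be big. If every finite \'etale covering of $U$ extends to $X$, then every stratified bundle on $U$ extends to $X$.
\end{cor}
\begin{proof}
For a closed point $x\in X$, let $V$ be the preimage of $U$ in $\Spec\hat\sO_{X,x}$. By assumption $\pi_1(V)\to\pi_1(U)$ is trivial. So a stratified bundle $E$ on $U$ is trivial on $V$, by Theorem \ref{rel}. By flat base change, the reflexive extension of each $E_n$ is free at $x$. The isomorphisms $F^*E_{n+1}\simeq E_n$ extend by normality.
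\end{proof}

\section{Remarks and questions}

\subsection{} Complete local rings cannot be replaced by strictly henselian ones in Theorem \ref{main}. Let $\lambda=\sum\lambda_np^n\in\mathbb Z_p$. The units $(1+t)^{\lambda_n}$ define a stratified line bundle on the henselization of $k[t]$ at $0$. It is trivial only if the series $(1+t)^\lambda\in\mathbb F_p[[t]]$ is algebraic, and this happens for only countably many $\lambda$.

\subsection{} For a germ, the condition on the boundary is forced by simple connectedness (Lemma \ref{big}). For a projective variety we have to assume it. It is used to find a punctured surface in the cone which avoids the boundary. So our proof says nothing about quasi-projective varieties with a divisor at infinity. The passage to the cone is also the reason why we require $X$ to be projective rather than proper.

\subsection{} In the situation of Theorem \ref{rel}, suppose instead that $\pi_1(V)\to\pi_1(U)$ is surjective. Is the induced homomorphism between the Tannaka groups of stratified bundles faithfully flat? Results of this kind for projective varieties are in \cite{SZ} and \cite{La}. We have not proved it for germs. Our method would require a version of Proposition \ref{family} which keeps track of subbundles.

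\end{document}
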